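\documentclass[a4paper,twoside,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\om}{\omega}
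\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The Poisson formula for singular random walks]{The Poisson formula for singular random walks on simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected non-compact simple linear Lie group, let $P$ be a minimal parabolic subgroup, and let $\mu$ be a probability measure on $G$ with finite first moment whose support generates a dense subsemigroup. If $\mu$ has a density, Furstenberg's Poisson formula represents every bounded $\mu$-harmonic function on $G$ as an integral over $G/P$. We address the question of whether this remains true for singular measures. We prove that the formula holds whenever $\mu$ is not purely atomic, and that it can fail for symmetric finitely supported measures. For finitely supported measures with algebraic entries, we find the threshold: the formula holds if the Avez entropy exceeds twice the exponential decay rate of the Harish-Chandra function along the walk, and it fails if the entropy is smaller. In the positive cases, we also obtain Furstenberg's correspondence between stationary and $P$-invariant measures on all compact metrizable $G$-spaces.
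\end{abstract}

\maketitle

\section{Introduction}

The Poisson formula of Furstenberg \cite{Fur63} describes the bounded harmonic functions of a random walk on a semisimple Lie group in terms of a flag manifold. It was proved for step distributions with a density, and it was extended by Azencott \cite{Aze} to those having a convolution power that is not singular with respect to the Haar measure (see also \cite{Rau}). Many natural random walks have no such regularity. Their steps may be distributed on a Cantor set, or on a finite set that generates a dense subgroup. The convergence of these walks to the flag manifold is well understood \cite{GR,GM,BQ}, but the description of their harmonic functions on the Lie group has remained open. We refer to the survey \cite{Bab} for background, and to Brofferio \cite{Bro}, who singles out the case of matrices with rational entries.

To state the problem, let $G\leq \SL_d(\R)$ be a connected non-compact simple Lie group with minimal parabolic subgroup $P$. Let $\mu$ be a Borel probability measure on $G$ that is \textbf{non-degenerate}, i.e.~whose support generates a dense subsemigroup. Let $H^\infty(G,\mu)$ be the space of all $f\in L^\infty(G)$ with $f(x)=\int f(xg)\,d\mu(g)$ for Haar-almost every $x$. The space $G/P$ carries a unique $\mu$-stationary probability measure $\nu$, and the Poisson transform
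\[
\cP\colon L^\infty(G/P)\to H^\infty(G,\mu),\qquad \cP\phi(x)=\int_{G/P}\phi(x\xi)\,d\nu(\xi),
\]
is an isometric embedding. Here $G/P$ is equipped with the Lebesgue measure class, and $\cP\phi$ is defined almost everywhere by Fubini's theorem.

\begin{defn}
The \textbf{Poisson formula} holds for $\mu$ if $\cP$ is surjective, that is, if $G/P$ is the Poisson boundary of $(G,\mu)$.
\end{defn}

Our first result shows that any amount of continuity suffices. It applies, for instance, to atomless measures carried by sets of Hausdorff dimension zero.

\begin{thm}\label{T:intro-continuous} (Theorem \ref{T:continuous})
Let $\mu$ be a non-degenerate probability measure on $G$ with finite first moment. If $\mu$ is not purely atomic, then the Poisson formula holds for $\mu$.
\end{thm}

For purely atomic measures, the answer depends on the Avez entropy $h(\mu)$. The quantity with which it has to be compared is
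\[
\Lambda(\mu):=-2\lim_{n\to\infty}\frac1n\int_G\log\Xi\,d\mu^{*n},
\]
where $\Xi$ is the Harish-Chandra function of $G$. For $G=\SL_d(\R)$, we have $\Lambda(\mu)=\sum_{i<j}(\lambda_i-\lambda_j)$, where $\lambda_1>\dots>\lambda_d$ are the Lyapunov exponents.

\begin{thm}\label{T:intro-threshold} (Theorems \ref{T:above} and \ref{T:below})
Let $\mu$ be a non-degenerate purely atomic probability measure on $G$ with finite first moment and finite entropy.
\begin{enumerate}[(i)]
\item If $h(\mu)>\Lambda(\mu)$ and $\mu$ is exponentially separated, then the Poisson formula holds for $\mu$.
\item If $h(\mu)<\Lambda(\mu)$, then the Poisson formula fails for $\mu$.
\end{enumerate}
\end{thm}

Exponential separation is introduced in Definition \ref{D:separated}. It is automatic for finitely supported measures on matrices with algebraic entries and, more generally, for measures on matrices over a number field with finite first moment with respect to the logarithmic height. Both alternatives occur on a given group such as $\SL_d(\Z[1/2])$.

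\begin{cor}\label{C:examples}
Let $\Gamma$ be a finitely generated dense subgroup of $\SL_d(\R)$, $d\geq 2$, with algebraic entries. There are symmetric finitely supported probability measures $\mu_+$ and $\mu_-$, each with support generating $\Gamma$, such that the Poisson formula holds for $\mu_+$ and fails for $\mu_-$.
\end{cor}

In the positive cases, we obtain a classification of stationary measures, which for absolutely continuous $\mu$ is due to Furstenberg \cite{FurNC}.

\begin{cor}\label{C:stationary}
Let $\mu$ be as in Theorem \ref{T:intro-continuous} or Theorem \ref{T:intro-threshold}(i), and let $X$ be a compact metrizable $G$-space. Then
\[
\beta_0\mapsto\int_{G/P}g\beta_0\,d\nu(gP)
\]
is a bijection from the $P$-invariant onto the $\mu$-stationary probability measures on $X$.
\end{cor}

The threshold comes from an idea of Anderson-Sackaney, de Laat, Samei and Wiersma \cite[Theorems 3.9 and 4.1]{ALSW}. Up to a polynomial factor, $\Xi^{-2}$ has an integrable inverse, and polynomial factors do not affect exponential rates. Hence the growth rate of $\Xi^{-2}$ along a random walk bounds its entropy. They apply this to measures with a density and to measures on lattices. On a dense subgroup, the same weight only bounds the entropy that is visible at unit scale (Lemma \ref{L:cover}). If $h(\mu)>\Lambda(\mu)$, there must therefore be exponentially many products that are distinct but close. We exchange two such products at a late stage of a sample path. This hardly changes the limit of a harmonic function, while the earlier steps magnify the difference to a unipotent element of unit size. The limit is then forced to be invariant under unipotent elements. This exchange is modelled on the computation of essential values of cocycles \cite{Sch} and on the exponential drift of Benoist and Quint \cite{BQdrift}.

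Let us compare our results with earlier work. For a countably supported $\mu$, one can also consider harmonic functions on the countable group $\Gamma$ generated by the support. The corresponding boundary has been identified for discrete groups \cite{Led,Kai,CFFT} and for groups of rational matrices \cite{BS}. This is a different object, since harmonic functions on a dense subgroup need not extend to $G$. Brofferio \cite{Bro} constructs the boundary of $(G,\mu)$ from that of $(\Gamma,\mu)$ and computes it for Baumslag--Solitar subgroups of the affine group. To our knowledge, no general result was available for singular measures on simple Lie groups. The comparison of entropy with Lyapunov exponents under exponential separation is familiar from the dimension theory of Hochman \cite{Hoc} and Hochman--Solomyak \cite{HS}, but we do not use their inverse theorems.

Our results do not cover every purely atomic measure. We leave open the borderline case $h(\mu)=\Lambda(\mu)$, the case of infinite entropy, and the question of whether separation is needed in Theorem \ref{T:intro-threshold}(i). For the dimension of self-similar measures on the line, the separation hypothesis has recently been removed \cite{OAI}.

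\section{Preliminaries}

\subsection{Notation and conventions}

Throughout, $G\leq\SL_d(\R)$ is a connected non-compact Lie group with simple Lie algebra $\fg$ and Haar measure $\vol$. After a conjugation, $G$ is stable under transposition. Let $G=KAN$ be an Iwasawa decomposition with $K=G\cap\mathrm{SO}(d)$ and $A$ consisting of symmetric matrices. Let $M$ be the centralizer of $A$ in $K$, and put $P=MAN$, $\bar N=N^T$ and $\bar P=P^T$. The restricted root spaces $\fg_\alpha$ are orthogonal for the inner product $\mathrm{tr}(XY^T)$. For $b=ma\in MA$, we write $\alpha(b)=\alpha(\log a)$, so that $\Ad(b)$ acts on $\fg_\alpha$ as $e^{\alpha(b)}$ times an isometry. The sum of the positive roots, with multiplicities, is denoted by $2\rho$.

Multiplication is a diffeomorphism from $\bar N\times MA\times N$ onto the open set $\bar NP$. For $g=\bar nbv$ in this set, we put
\[
\pp(g)=bv\in P\qquad\text{and}\qquad\dd(g)=b\in MA.
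\]
Let $\kappa\colon G\to\fa$ be the Cartan projection, and let $\sg\colon G\times G/P\to\fa$ be the Iwasawa cocycle, defined by $gk\in K\exp(\sg(g,kP))N$ for $k\in K$. The $K$-invariant probability measure $\nu_K$ on $G/P$ satisfies
\begin{equation}\label{Eq:RN}
\frac{d(g^{-1}\nu_K)}{d\nu_K}(\xi)=e^{-2\rho(\sg(g,\xi))}.
\end{equation}
We use the length function $\fL(g)=\log\max\{\|g\|,\|g^{-1}\|\}$. From now on, $\mu$ is non-degenerate and has \textbf{finite first moment}, i.e.~$\int\fL\,d\mu<\infty$.

\subsection{Random walks and entropy}

Let $(\Omega,\Pb)=(G,\mu)^{\Z}$, with elements $\om=(g_i)_{i\in\Z}$ and ergodic shift $\theta\om=(g_{i+1})_{i\in\Z}$, and put $W_n=g_1\cdots g_n$. The \textbf{past} of $\om$ is $(g_i)_{i\leq0}$, and its \textbf{future} is $(g_i)_{i\geq1}$. If $\mu$ is purely atomic with finite Shannon entropy $H(\mu)$, its \textbf{Avez entropy} is $h(\mu)=\lim_n\frac1nH(\mu^{*n})$, and by \cite{Der,KV},
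\begin{equation}\label{Eq:Shannon}
-\tfrac1n\log\mu^{*n}(W_n)\to h(\mu)\qquad\text{almost surely.}
\end{equation}

\begin{defn}\label{D:separated}
The measure $\mu$ is \textbf{exponentially separated} if there are $C_*>0$ and sets $\mathcal S_n\subseteq G$ with $\mu^{*n}(\mathcal S_n)\to1$ such that $\|B'B^{-1}-1\|\geq e^{-C_*n}$ for all distinct $B,B'\in\mathcal S_n$.
\end{defn}

\begin{rem}\label{R:height}
Let $\mathbb K\subseteq\R$ be a number field. For $g\in\SL_d(\mathbb K)$, put
\[
\mathrm{ht}(g)=\sum_v\log\max\{\|g\|_v,\|g^{-1}\|_v\},
\]
where the places $v$ of $\mathbb K$ are counted with their local degrees. This is a length function whose balls grow at most exponentially. For $\gamma\neq1$, the product formula, applied to a non-zero entry of $\gamma-1$, gives $\|\gamma-1\|\geq ce^{-\mathrm{ht}(\gamma)}$ with $c=c(\mathbb K)>0$. Hence every $\mu$ on $G\cap\SL_d(\mathbb K)$ with $\int\mathrm{ht}\,d\mu<\infty$ has finite entropy and is exponentially separated: take $\mathcal S_n=\{\mathrm{ht}\leq Cn\}$ with $C>\int\mathrm{ht}\,d\mu$.
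\end{rem}

\subsection{The Furstenberg boundary}\label{subsec:flags}

We use the following results of Furstenberg, Guivarc'h--Raugi and Gol'dsheid--Margulis; see \cite[Chapters 4 and 10]{BQ}.
\begin{enumerate}[(F1)]
\item A $\mu$-stationary probability measure on the projective space of an irreducible finite-dimensional real representation of $G$ vanishes on proper subspaces.
\item There is a unique $\mu$-stationary probability measure $\nu$ on $G/P$. It gives full mass to every translate of $\bar NP/P$. Almost surely, $W_n\nu$ converges to a Dirac measure $\delta_{\xi(\om)}$.
\item The \textbf{Lyapunov vector} $\lambda_\mu=\iint\sg\,d\mu\,d\nu$ satisfies $\alpha(\lambda_\mu)>0$ for every positive root $\alpha$, and $\frac1n\kappa(W_n)\to\lambda_\mu$ almost surely and in $L^1$.
\end{enumerate}
Non-degeneracy implies that $\nu$ has full support. Write $W_n=k_na_nk_n'$ with $k_n,k_n'\in K$ and $a_n=\exp\kappa(W_n)$. By (F3), conjugation by $a_n$ contracts compact subsets of $\bar N$ to the identity. By (F2), every limit point $k$ of $(k_n)$ therefore satisfies $kP=\xi(\om)$. We fix a Borel function $s(\om)\in K$ of the future with $s(\om)P=\xi(\om)$ almost surely. We also fix $\chi>0$ with $\chi<\alpha(\lambda_\mu)$ for all positive roots $\alpha$.

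\subsection{The Harish-Chandra function}

Let $\Xi(g)=\int e^{-\rho(\sg(g,\xi))}\,d\nu_K(\xi)$. Harish-Chandra's estimates \cite[Section 4.6]{GV} give $C,D>0$ such that
\[
e^{-\rho(\kappa(g))}\leq\Xi(g)\leq C(1+\fL(g))^De^{-\rho(\kappa(g))}
\qquad\text{and}\qquad
\frac{\Xi}{(1+\fL)^D}\in L^2(G).
\]
Together with (F3), they show that $\Lambda(\mu)=2\rho(\lambda_\mu)$. The next lemma is the form in which we use the argument of \cite[Theorem 4.1]{ALSW}. Call $\mathcal C\subseteq G$ an \textbf{$r$-cell} if $\|B'B^{-1}-1\|\leq r$ for all $B,B'\in\mathcal C$.

\begin{lem}\label{L:cover}
Let $r,\eps>0$. There are sets $\mathcal T_n\subseteq G$ with $\mu^{*n}(\mathcal T_n)\to1$ such that, for large $n$, the set $\mathcal T_n$ is a union of at most $e^{(\Lambda(\mu)+\eps)n}$ $r$-cells.
\end{lem}

\begin{proof}
Let $\varpi=(1+\fL)^{2D}\Xi^{-2}$. Then $\varpi^{-1}\in L^1(G)$, and $\frac1n\log\varpi(W_n)\to\Lambda(\mu)$ almost surely. Put $\mathcal T_n=\{\varpi\leq e^{(\Lambda(\mu)+\eps/2)n}\}$. Let $O$ be a compact symmetric identity neighbourhood such that $O^2$ is an $r$-cell, and choose a maximal family of points $x_i\in\mathcal T_n$ for which the sets $Ox_i$ are disjoint. The $r$-cells $O^2x_i$ cover $\mathcal T_n$. By the cocycle relation, $\varpi$ changes by a bounded factor under left multiplication by $O$. Hence each $Ox_i$ contributes at least a constant times $e^{-(\Lambda(\mu)+\eps/2)n}$ to $\int_G\varpi^{-1}$, which bounds the number of points.
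\end{proof}

\section{Boundary maps and their stabilizers}\label{sec:boundarymaps}

\subsection{Boundary maps}

\begin{defn}
Let $Z$ be a compact metric space with a continuous $G$-action. A \textbf{boundary map} is a Borel function $z\colon\Omega\to Z$ of the future such that $z(\om)=g_1z(\theta\om)$ almost surely. We call $\mu$ \textbf{rigid} if every boundary map is of the form $z(\om)=s(\om)y_0$ for a $P$-fixed point $y_0\in Z$.
\end{defn}

\begin{prop}\label{P:rigid}
If $\mu$ is rigid, then the Poisson formula and the conclusion of Corollary \ref{C:stationary} hold for $\mu$.
\end{prop}

\begin{proof}
Let $f\in H^\infty(G,\mu)$, let $\psi\in C_c(G)$ be a probability density, and put $f_\psi(g)=\int\psi(x)f(xg)\,dx$. This function is harmonic at every point, and its right translates form an equicontinuous family. Their closure $Z$ for locally uniform convergence is a compact metrizable $G$-space under $(g\cdot F)(x)=F(xg)$. By martingale convergence on a countable dense set of points $x$, the limit $z(\om)=\lim_nW_n\cdot f_\psi$ exists almost surely. It is a boundary map with mean $f_\psi$. By rigidity, $f_\psi=\cP y_0$ for some $y_0\in C(G/P)$ with $\|y_0\|_\infty\leq\|f\|_\infty$. Now let $\psi$ run through an approximate identity. Since $\cP$ is weak$^*$-continuous, any weak$^*$ limit point $\phi$ of the functions $y_0$ satisfies $\cP\phi=f$.

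Next, let $\beta$ be a $\mu$-stationary probability measure on $X$. Then $z(\om)=\lim_nW_n\beta$ is a boundary map into the space of probability measures on $X$, and its mean is $\beta$. By rigidity, $\beta=\int g\beta_0\,d\nu(gP)$ with $\beta_0$ invariant under $P$. Conversely, every $\beta$ of this form is stationary. It determines $\beta_0$, because $W_n\beta\to s(\om)\beta_0$ by (F2).
\end{proof}

The following lemma reduces rigidity to invariance under $N$.

\begin{lem}\label{L:NtoP}
Let $z$ be a boundary map such that $s(\om)^{-1}z(\om)$ is almost surely fixed by $N$. Then $s(\om)^{-1}z(\om)$ is almost surely equal to a single $P$-fixed point.
\end{lem}

\begin{proof}
Let $\nu_Z$ be the law of $z$. We start with a standard martingale argument (cf.~\cite{Rau,GR}). For $\phi\in C(Z,\R)$, put $f(g)=\int\phi\,d(g\nu_Z)$. The martingale $f(W_n)$ converges to $\phi(z(\om))$, and for every $r\in\N$,
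\[
\sum_n\E\int|f(W_ng)-f(W_n)|^2\,d\mu^{*r}(g)=\sum_n\big(\E f(W_{n+r})^2-\E f(W_n)^2\big)\leq r\|\phi\|_\infty^2.
\]
Thus, almost surely, $W_ng\nu_Z\to\delta_{z(\om)}$ for every $r$ and $\mu^{*r}$-almost every $g$. By non-degeneracy, this holds for all $g$ in a countable dense set $\mathcal D\subseteq G$ depending on $\om$.

Fix a typical $\om$. Pass to a subsequence along which $k_n\to k$, $k_n'\to k'$, and $W_ngz'\to z(\om)$ for all $g\in\mathcal D$ and $\nu_Z$-almost every $z'$. By assumption, we can choose such a point of the form $z'=xy'$, with $x\in G$ and $y'$ fixed by $N$. Let $g\in\mathcal D$ satisfy $k'gx\in\bar NP$. For large $n$, write $k_n'gx=\bar n_nb_nv_n\in\bar N\cdot MA\cdot N$. Then
\[
W_ngz'=k_n\,(a_n\bar n_na_n^{-1})\,b_n\,a_ny',
\]
and hence $a_ny'\to\dd(k'gx)^{-1}k^{-1}z(\om)$. The sequence $a_ny'$ does not depend on $g$, while $\dd(k'gx)$ ranges over a dense subset of $MA$. So $k^{-1}z(\om)$ is fixed by $MA$. Since $k\in s(\om)M$, the point $s(\om)^{-1}z(\om)$ is fixed by $P$. As $s(\om)^{-1}g_1s(\theta\om)\in P$, this point is a $\theta$-invariant function of $\om$, and so it is almost surely constant.
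\end{proof}

\subsection{Diagonalizing the walk}

Applying (F2) to the sequence $g_0^T,g_{-1}^T,\dots$ and transposing, we obtain a function $\zeta(\om)\in\bar P\backslash G$ of the past with $\zeta(\theta\om)=\zeta(\om)g_1$. Its law has full support. Choose a Borel function $t(\om)\in K$ of the past with $\zeta(\om)=\bar Pt(\om)$, and define $b(\om)\in MA$ by
\[
t(\om)g_1\in\bar N\,b(\om)\,t(\theta\om).
\]
The $A$-component of $b(\om)$ is $\exp\sg(g_1^T,\zeta(\om)^T)$. Since $\kappa(g^T)=\kappa(g)$, its logarithm has mean $\lambda_\mu$. The function $w(\om)=\max_\alpha|\alpha(b(\om))|$ is integrable. The products
\[
b_j(\om)=b(\theta^{-j}\om)\cdots b(\theta^{-1}\om),\qquad b_0=1,
\]
depend only on the past, and by the ergodic theorem,
\begin{equation}\label{Eq:growth}
\tfrac1j\,\alpha(b_j)\to\alpha(\lambda_\mu)>\chi\qquad\text{almost surely, for every }\alpha>0.
\end{equation}

By (F2) and independence, $t(\om)s(\om)\in\bar NP$ almost surely. Hence there is a unique $c(\om)\in t(\om)^{-1}\bar N$ with $c(\om)P=\xi(\om)$. The coset $c(\om)M$ is a continuous function of the transverse pair $(\zeta(\om),\xi(\om))$. The element $c(\om)^{-1}g_1c(\theta\om)$ lies in both $P$ and $\bar Nb(\om)$, so it equals $b(\om)$. Given a boundary map $z$, we put $y(\om)=c(\om)^{-1}z(\om)$ and obtain
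\begin{equation}\label{Eq:y}
y(\theta^{-j}\om)=b_j(\om)\,y(\om).
\end{equation}

\begin{lem}\label{L:stabilizer}
For every boundary map $z$, there is a closed connected subgroup $N_0\leq N$, normal in $P$, which is almost surely the stabilizer of $y(\om)$ in $N$.
\end{lem}

\begin{proof}
Let $\mathfrak s(\om)$ be the Lie algebra of the stabilizer of $z(\om)$ in $s(\om)Ns(\om)^{-1}$. Then $\mathfrak s(\om)=\Ad(g_1)\mathfrak s(\theta\om)$. By ergodicity, its dimension $r$ is constant, so $\mathfrak s$ is a boundary map into a Grassmannian.

Decompose $\bigwedge^r\fg$ into irreducible representations $V_i$. The component in $V_i$ of a vector spanning $\bigwedge^r\mathfrak s(\om)$ is either almost surely zero or almost surely non-zero. In the second case, it defines a boundary map into the projective space of $V_i$, with law $\nu_i$, and $W_n\nu_i$ converges to the Dirac measure at its value. By (F3), along a subsequence the normalized operators $W_n$ on $V_i$ converge to $k\Pi k'$, where $\Pi$ is the projection onto the highest restricted weight space. By (F1), the component lies in the image of $k\Pi$, so it is fixed by $kNk^{-1}=s(\om)Ns(\om)^{-1}$. Lemma \ref{L:NtoP} now gives $\mathfrak s(\om)=\Ad(s(\om))\fn_0$ for a $P$-invariant subalgebra $\fn_0\subseteq\fn$.

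Put $N_0=\exp\fn_0$. Since $c(\om)\in s(\om)P$, the stabilizer of $y(\om)$ in $N$ has identity component $N_0$. Its image $\Delta(\om)$ in $N/N_0$ is discrete. By \eqref{Eq:y}, the group $\Delta(\theta^{-j}\om)$ is the conjugate of $\Delta(\om)$ by $b_j$. If $\Delta(\om)$ is non-trivial, then \eqref{Eq:growth} shows that the norm of the logarithm of a shortest non-trivial element of $\Delta(\theta^{-j}\om)$ tends to infinity. By Poincar\'e recurrence, this has probability zero.
\end{proof}

For the remainder of this section, we fix a boundary map $z$ and put $U=N/N_0$. By Lemma \ref{L:NtoP},
\begin{equation}\label{Eq:goal}
\mu\text{ is rigid if $U$ is trivial for every boundary map.}
\end{equation}
The Lie algebra of $U$ is an orthogonal sum $\fu=\bigoplus_{\alpha\in\Phi}\fu_\alpha$ of non-zero quotients of root spaces, where $\Phi$ is a set of positive roots. For $v\in U$, put $|v|=\|\log v\|$. For $g=\bar nbv\in\bar NP$, put $\pi(g)=vN_0\in U$.

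\subsection{Exchanging a block of steps}

We discard a $\theta$-invariant null set, so that all the identities above hold everywhere. Suppose that $\om$ and $\om'$ agree outside the coordinates $1,\dots,n$. Then they have the same $t=t(\om)$, the same $s_n=s(\theta^n\om)$ and the same $b_j$. Put
\[
B=W_n(\om),\qquad B'=W_n(\om'),\qquad\gamma=B'B^{-1}.
\]
The element $c(\om)^{-1}Bs_n$ lies in $P\cap\bar NtBs_n$, so
\begin{equation}\label{Eq:p}
tBs_n\in\bar NP\qquad\text{and}\qquad\pp(tBs_n)=c(\om)^{-1}Bs_n.
\end{equation}
We have $z(\om')=\gamma z(\om)$ and $c(\om)^{-1}c(\om')\in\bar N$. Therefore $y(\om')=q\,y(\om)$, where
\begin{equation}\label{Eq:q}
q=q(\om,\om'):=c(\om')^{-1}\gamma c(\om)=\pp(tB's_n)\,\pp(tBs_n)^{-1}=\pp\big(c(\om)^{-1}\gamma c(\om)\big).
\end{equation}

\begin{lem}\label{L:gap}
Let $\eps>0$ and $R>1$. There are $J\in\N$, $r>0$ and $\cG\subseteq\Omega$ with $\Pb(\cG)\geq1-\eps$ such that the following holds for every $n$. Suppose that $\om,\om'$ agree outside the coordinates $1,\dots,n$ and that $\|\dd(q)-1\|\leq r$. If $j\geq J$ and $\theta^{-j}\om,\theta^{-j}\om'\in\cG$, then
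\[
|b_j\,\pi(q)\,b_j^{-1}|\notin[1/R,R].
\]
\end{lem}

\begin{proof}
By Lemma \ref{L:stabilizer}, the compact set $\{vy(\om):v\in U,\ 1/R\leq|v|\leq R\}$ does not contain $y(\om)$. Hence there is $r>0$ such that, outside a set of measure $\eps/2$,
\[
\dist(b'vy(\om),y(\om))>2r
\]
for all these $v$ and all $b'\in MA$ with $\|b'-1\|\leq r$. Since $y$ is measurable, there are $J$ and a function $\tilde y$ of $(g_i)_{i\leq J}$ such that $\dist(y,\tilde y)\leq r$ outside a set of measure $\eps/2$. Let $\cG$ be the complement of these two exceptional sets.

In the situation of the lemma, $\theta^{-j}\om$ and $\theta^{-j}\om'$ agree in all coordinates up to $J$, so their images under $y$ are within distance $2r$. By \eqref{Eq:y}, the element $b_jqb_j^{-1}$ maps the first image to the second. Its $MA$-component is conjugate to $\dd(q)$ by an element of $M$, and is thus within $r$ of the identity. Its $U$-component is $b_j\pi(q)b_j^{-1}$. The assertion follows.
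\end{proof}

\section{Measures with a continuous part}

If $\mu$ has a continuous part, it is enough to exchange a single step. The time at which the difference reaches unit size is random, and the main point is to show that the path is still typical at that time.

\begin{thm}\label{T:continuous}
If $\mu$ is not purely atomic, then $\mu$ is rigid. In particular, the Poisson formula holds for $\mu$.
\end{thm}

\begin{proof}
By \eqref{Eq:goal}, we may assume, for a contradiction, that $U$ is non-trivial for some boundary map. Let $\mu_0\leq\mu$ be a non-zero atomless measure with compact support. For small $r_1>0$, partition $\supp\mu_0$ into finitely many Borel $r_1$-cells, and put
\[
\Upsilon=\sum_{\mathcal C}\frac{\mu_0|_{\mathcal C}\otimes\mu_0|_{\mathcal C}}{\mu_0(\mathcal C)},
\]
where the sum is over the cells of positive measure. This measure on $G\times G$ is symmetric, has marginals $\mu_0$, and vanishes on the diagonal. Let $\Qb$ be the measure on pairs $(\om,\om')$ for which $(B,B')=(g_1,g_1')$ is distributed according to $\Upsilon$, and all other coordinates are shared and independent with law $\mu$. Both marginals of $\Qb$ are dominated by $\Pb$. Put $X=\log(B'B^{-1})\neq0$.

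\smallskip
\emph{Step 1: the size of $q$.} We claim that there are $c_0,C_0>0$ such that, for all sufficiently small $r_1$, the event $E_0$ defined by
\[
\|\dd(q)-1\|\leq C_0\|X\|\quad\text{and}\quad C_0^{-1}\|X\|\leq\|(\log\pi(q))_\alpha\|\leq C_0\|X\|\ \ (\alpha\in\Phi)
\]
satisfies $\Qb(E_0)\geq c_0$. Let $\pr_\alpha\colon\fg\to\fu_\alpha$ be the natural projection. By \eqref{Eq:q}, uniformly for $c(\om)$ in a compact set,
\[
\dd(q)=1+O(\|X\|),\qquad(\log\pi(q))_\alpha=\pr_\alpha\Ad(c(\om)^{-1})X+O(\|X\|^2).
\]
Let $X_0\in\fg$ be a unit vector and $B_0\in\supp\mu_0$. Since $\Ad$ is irreducible, none of the analytic functions $c\mapsto\pr_\alpha\Ad(c^{-1})X_0$ vanishes identically. So there is $c\in G$ at which all of them are non-zero. This property only depends on $cMA$, that is, on the pair $(\bar Pc^{-1},cP)$. We have $\xi(\om)=B\xi(\theta\om)$, and the pair $(\zeta(\om),\xi(\theta\om))$ is independent of $(B,B')$ and has full support. Hence there is an open set of such pairs, of positive probability, on which $c(\om)$ is bounded and all $\|\pr_\alpha\Ad(c(\om)^{-1})X\|/\|X\|$ are bounded below, uniformly for $(X/\|X\|,B)$ near $(X_0,B_0)$. The claim follows by compactness.

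\smallskip
\emph{Step 2: the first passage time.} By \eqref{Eq:growth}, there is $C_1$ such that the event
\[
E_1=\{\alpha(b_j)\geq\chi j-C_1\text{ for all }j\geq0\text{ and }\alpha\in\Phi\}
\]
has probability at least $1-c_0/2$. Put $\Theta_j=\max_{\alpha\in\Phi}\alpha(b_j)$, and for integers $l\geq1$ let $\tau_l=\min\{j:\Theta_j\geq l\}$. All of these depend only on the past. On the space of pairs, put $l(B,B')=\lfloor-\log\|X\|\rfloor$ and $\tau=\tau_{l(B,B')}$. We claim that for every Borel set $\cB\subseteq\Omega$,
\begin{equation}\label{Eq:UI}
\Qb\big(E_1\cap\{\theta^{-\tau}\om\in\cB\}\big)\leq\E[\Psi\one_{\cB}]+\Pb(\cB)^{1/2},\qquad\Psi:=1+\frac{C_1+w}{\chi}.
\end{equation}
By symmetry, the same bound then holds with $\om'$ in place of $\om$.

Let $f_l$ be the density, with respect to $\mu$, of the first marginal of the restriction of $\Upsilon$ to $\{l(B,B')=l\}$. Then $\sum_lf_l\leq1$. Let $I_{j,l}(\om)$ be the indicator of the event that $\theta^j\om\in E_1$ and $\tau_l(\theta^j\om)=j$. It depends only on $(g_i)_{i\leq j}$. Put
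\[
S=\sum_{j\geq1}\sum_lI_{j,l}\,f_l(g_{j+1}),\qquad\bar S=\sum_{j\geq1}\sum_lI_{j,l}\int f_l\,d\mu.
\]
By shift invariance, the left-hand side of \eqref{Eq:UI} equals $\E[S\one_\cB]$; in particular, $\E S\leq1$. The difference $S-\bar S$ is a sum over $j$ of martingale differences, and each inner sum in $S$ lies in $[0,1]$. Thus $\E(S-\bar S)^2\leq\E S\leq1$. By the Cauchy--Schwarz inequality, it remains to show that $\sum_jI_{j,l}\leq\Psi$ for every $l$.

Put $F_j=\Theta_j(\theta^j\om)$, and note that $b_j(\theta^j\om)=b(\om)\cdots b(\theta^{j-1}\om)$. If $I_{j,l}=1$, then
\[
l\leq F_j\leq\Theta_{j-1}(\theta^j\om)+w(\om)<l+w(\om).
\]
If also $I_{j',l}=1$ for some $j'<j$, then $\theta^j\om\in E_1$ gives $F_j\geq F_{j'}+\chi(j-j')-C_1$. Hence $j-j'\leq(C_1+w(\om))/\chi$. This proves \eqref{Eq:UI}.

\smallskip
\emph{Step 3: the contradiction.} The function $\Psi$ is integrable and does not depend on $r_1$. Choose $\eps>0$ such that the right-hand side of \eqref{Eq:UI} is at most $c_0/8$ whenever $\Pb(\cB)\leq\eps$. Choose $w_0\geq1$ with $\Pb(w>w_0)\leq\eps$, put $R=C_0e^{w_0}\dim N$, and let $J$, $r$ and $\cG$ be given by Lemma \ref{L:gap}. The pairs in $E_0\cap E_1$ that satisfy
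\[
w(\theta^{-\tau}\om)\leq w_0,\qquad\theta^{-\tau}\om\in\cG,\qquad\theta^{-\tau}\om'\in\cG
\]
have measure at least $c_0/8$. As $r_1\to0$, we have $\Qb(\tau<J)\to0$. For small $r_1$, there is therefore such a pair with $\tau\geq J$ and $\|\dd(q)-1\|\leq r$. For this pair, with $l=l(B,B')$, we have $l\leq\Theta_\tau\leq l+w_0$ and $e^{-l-1}<\|X\|\leq e^{-l}$. By the definition of $E_0$,
\[
1/R\leq(eC_0)^{-1}\leq|b_\tau\pi(q)b_\tau^{-1}|\leq R,
\]
contrary to Lemma \ref{L:gap}. The last assertion follows from Proposition \ref{P:rigid}.
\end{proof}

\section{Atomic measures and the entropy threshold}

In this section, $\mu$ is purely atomic with finite entropy.

\subsection{Entropy above the threshold}

Suppose that the group $U$ associated with some boundary map is non-trivial. Then $V=\fu/[\fu,\fu]$ is non-zero. For $g\in\bar NP$, let $\varphi(g)\in V$ be the image of $\log\pi(g)$. We first show that finitely many translates of $\varphi$ distinguish nearby elements of $G$.

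\begin{lem}\label{L:detect}
There are $C_2,r_2>0$ and non-empty open sets $O_1,\dots,O_k\subseteq K\times K$, invariant under $(t,s)\mapsto(mt,sm')$ for $m,m'\in M$, with the following property. Let $(t_i,s_i)\in O_i$, and let $B,B'\in G$ satisfy $\|B'B^{-1}-1\|\leq r_2$ and $t_iBs_i,\,t_iB's_i\in\bar NP$ for all $i$. Then
\[
\|B'B^{-1}-1\|\leq C_2e^{C_2\fL(B)}\max_i\|\varphi(t_iB's_i)-\varphi(t_iBs_i)\|.
\]
\end{lem}

\begin{proof}
Let $\pr\colon\fg\to\fn$ be the orthogonal projection, and put $f(g)=\det(\pr\Ad(g)|_{\fn})$. This polynomial does not vanish on $\bar NP$. For $\bar p\in\bar P$, $p\in P$ and $g\in\bar NP$, we have
\[
f(\bar pgp)=f(\bar p)f(g)f(p),\qquad\varphi(\bar pgp)=\Ad(\dd(p))^{-1}\varphi(g)+\varphi(p).
\]
The function $f\varphi$ is also polynomial. Indeed, fix a regular element $H_0\in\fa$, and for $g\in\bar Pv$ with $v\in N$, write $\Ad(v^{-1})H_0=H_0+Y$. Then $Y\in\fn$ solves the linear system $\pr\Ad(g)(H_0+Y)=0$, whose determinant is $f(g)$, and $Y\equiv[H_0,\log v]$ modulo $[\fn,\fn]$. So the assertion follows from Cramer's rule.

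Consequently,
\[
F_{B,B'}(t,s)=f(tBs)f(tB's)\big(\varphi(tB's)-\varphi(tBs)\big)
\]
extends to a polynomial map $G\times G\to V$ of degree bounded independently of $B,B'$. It satisfies
\[
F(\bar pt,sp)=f(\bar p)^2f(p)^2\Ad(\dd(p))^{-1}F(t,s).
\]
Let $\mathcal V$ be the finite-dimensional space of all polynomial maps with this degree bound and this transformation rule, equipped with some norm. Since $G=\bar PK=KP$, an element of $\mathcal V$ is determined by its restriction to $K\times K$, and hence by its values at finitely many fixed points of $K\times K$. Moreover, $\|F(mt,sm')\|=\|F(t,s)\|$. We thus find open sets $O_i$ as in the statement and a constant $C$ such that $\|F\|\leq C\max_i\|F(t_i,s_i)\|$ for all $F\in\mathcal V$ and all $(t_i,s_i)\in O_i$.

With $\gamma=B'B^{-1}$, we have $F_{1,\gamma}(t,s)=F_{B,B'}(t,B^{-1}s)$. For $\gamma$ near $1$, the norm of this translation on $\mathcal V$ and the factors $|f(t_iBs_i)f(t_iB's_i)|$ are at most exponential in $\fL(B)$. It therefore suffices to show that the smooth map $\gamma\mapsto F_{1,\gamma}$, which vanishes at $1$, has injective differential there. If $X\in\fg$ is in the kernel, then evaluation at $(t,t^{-1})$ gives $d\varphi_1(\Ad(t)X)=0$ for all $t\in G$. Since $d\varphi_1\neq0$ and $\Ad$ is irreducible, $X=0$.
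\end{proof}

\begin{thm}\label{T:above}
If $\mu$ is exponentially separated and $h(\mu)>\Lambda(\mu)$, then $\mu$ is rigid. In particular, the Poisson formula holds for $\mu$.
\end{thm}

\begin{proof}
We assume that $U$ is non-trivial for some boundary map, and prove that $h(\mu)\leq\Lambda(\mu)$. By \eqref{Eq:goal} and Proposition \ref{P:rigid}, this gives the theorem.

\smallskip
\emph{Step 1: choice of constants.} Let $k$, $O_i$, $C_2$ and $r_2$ be as in Lemma \ref{L:detect}. The number
\[
\beta=\min_i\Pb\big((t(\om),s(\theta^n\om))\in O_i\big)
\]
is positive and independent of $n$. Choose a compact set $\mathcal K\subseteq G$ with $\Pb(c(\om)\notin\mathcal K)\leq\beta/(8k)$. Fix $C_3>\int\fL\,d\mu$ and an integer $T$ with
\begin{equation}\label{Eq:T}
\chi T>C_*+(C_2+2)C_3.
\end{equation}
The group law of $U$ is polynomial in exponential coordinates. Hence there is $C_4$ such that, for every $a\geq0$, the set $\{v\in U:|v|\leq e^a\}$ can be partitioned into at most $e^{C_4(1+a)}$ parts, in each of which $|v'v^{-1}|\leq1$ for all $v,v'$.

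Now let $0<\eps<1/2$; the constants chosen so far do not depend on it. Choose $\eps'>0$ such that the integral of $1+w$ over any set of measure at most $2\eps'$ is less than $\eps$. Choose $w_0\geq0$ with $\Pb(w>w_0)\leq\eps'$. Apply Lemma \ref{L:gap} with $\eps'$ and $R=2e^{w_0}$ to obtain $J$, $r$ and $\cG$, and remove $\{w>w_0\}$ from $\cG$. Then $\E[(1+w)\one_{\Omega\setminus\cG}]<\eps$. By \eqref{Eq:q}, there is $0<r_3\leq r_2$ such that $c(\om)\in\mathcal K$ and $\|\gamma-1\|\leq r_3$ imply
\begin{equation}\label{Eq:small}
\|\dd(q)-1\|\leq r,\qquad\max_\alpha|\alpha(\dd(q))|\leq\log2,\qquad|\pi(q)|\leq\tfrac12.
\end{equation}
Let $\mathcal T_n$ be given by Lemma \ref{L:cover} for $r_3$ and $\eps$.

\smallskip
\emph{Step 2: typical words.} Define the set of bad times
\[
\mathcal E(\om)=\{1\leq j\leq Tn:\ j<J\text{ or }\theta^{-j}\om\notin\cG\}.
\]
Let $\Omega_n$ be the event on which the following conditions hold:
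\begin{enumerate}[(a)]
\item $W_n\in\mathcal S_n\cap\mathcal T_n$, $\fL(W_n)\leq C_3n$ and $\mu^{*n}(W_n)\leq e^{-(h(\mu)-\eps)n}$;
\item $c(\om)\in\mathcal K$, and $\alpha(b_{Tn})\geq\chi Tn$ for all $\alpha\in\Phi$;
\item $\sum_{j\in\mathcal E(\om)}(1+w(\theta^{-j}\om))\leq\eps Tn$.
\end{enumerate}
By \eqref{Eq:Shannon}, \eqref{Eq:growth} and the ergodic theorem, $\Pb(\Omega\setminus\Omega_n)\leq\beta/(4k)$ for large $n$.

Call the coordinates outside $1,\dots,n$ an \textbf{environment}. By Fubini's theorem, for each $i\leq k$ there is an environment for which $(t,s_n)\in O_i$ and the conditional probability of $\Omega_n$ is at least $1-1/(2k)$. Let $\mathcal W$ be the set of words $(g_1,\dots,g_n)$ that give an element of $\Omega_n$ in each of these $k$ environments. Then $\mu^{\otimes n}(\mathcal W)\geq1/2$. By (a), the words in $\mathcal W$ have at least $\frac12e^{(h(\mu)-\eps)n}$ distinct products.

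Partition $\mathcal W$ into at most $e^{(\Lambda(\mu)+\eps)n}$ families, such that the products in each family lie in one $r_3$-cell. We shall subdivide each family into few parts on which the product is constant.

\smallskip
\emph{Step 3: subdivision in one environment.} Fix one family and one of the $k$ environments, and regard the words as elements of $\Omega_n$. By (c), there are at most $e^{H_2(\eps)Tn}$ possibilities for $\mathcal E(\om)$, where $H_2$ is the binary entropy function. Let $\mathcal F$ be a subfamily on which $\mathcal E(\om)=\mathcal E$ is constant. The elements $t$, $s_n$, $b_j$ and the numbers $w_j=w(\theta^{-j}\om)$, $j\geq1$, are the same for all $\om\in\mathcal F$.

Fix a member of $\mathcal F$ with product $B_*$, and put $d_*=\dd(tB_*s_n)$. For $\om\in\mathcal F$ with product $B$, define
\[
x_j(\om)=(b_jd_*)\,\pi(tBs_n)\,(b_jd_*)^{-1}\in U,\qquad\ell_j(\om,\om')=|x_j(\om')x_j(\om)^{-1}|.
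\]
By \eqref{Eq:q},
\begin{equation}\label{Eq:piq}
\pi(q)=\dd(tBs_n)\,\pi(tB's_n)\pi(tBs_n)^{-1}\,\dd(tBs_n)^{-1}.
\end{equation}
By \eqref{Eq:small}, the values of any root at $d_*$ and at $\dd(tBs_n)$ differ by at most $\log2$. Hence
\begin{equation}\label{Eq:compare}
\tfrac12\,\ell_j(\om,\om')\leq|b_j\pi(q)b_j^{-1}|\leq2\,\ell_j(\om,\om').
\end{equation}

Call a subset of $\mathcal F$ \textbf{$j$-small} if $\ell_j\leq1$ on all of its pairs. By \eqref{Eq:small} and \eqref{Eq:compare}, the set $\mathcal F$ is $0$-small. On a $(j-1)$-small set, we have $\ell_j\leq e^{w_j}$. There are two cases.

If $j\notin\mathcal E$, then $w_j\leq w_0$, so $|b_j\pi(q)b_j^{-1}|\leq R$. Lemma \ref{L:gap} improves this bound to $1/R$, and hence $\ell_j\leq2/R\leq1$. The set is thus already $j$-small.

If $j\in\mathcal E$, fix a member $\om_0$ of the set and apply the definition of $C_4$ to the points $x_j(\om)x_j(\om_0)^{-1}$. This splits the set into at most $e^{C_4(1+w_j)}$ subsets that are $j$-small.

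By induction and (c), the set $\mathcal F$ splits into at most $e^{C_4\eps Tn}$ subsets that are $Tn$-small. For a pair in one of them, (b) and \eqref{Eq:compare} give $|\pi(q)|\leq2e^{-\chi Tn}$. On $V$, the element $\dd(tBs_n)$ acts in the same way as $\pp(tBs_n)=c(\om)^{-1}Bs_n$; see \eqref{Eq:p}. So \eqref{Eq:piq} yields
\begin{equation}\label{Eq:close}
\|\varphi(tB's_n)-\varphi(tBs_n)\|\leq C_{\mathcal K}\,e^{(2C_3-\chi T)n},
\end{equation}
where $C_{\mathcal K}$ depends only on $\mathcal K$.

\smallskip
\emph{Step 4: counting.} In each family, take the common refinement of the $k$ partitions from Step 3. If two words lie in the same part, their products $B,B'$ satisfy \eqref{Eq:close} in all $k$ environments. By Lemma \ref{L:detect} and \eqref{Eq:T}, we have $\|B'B^{-1}-1\|<e^{-C_*n}$ for large $n$. Since $B,B'\in\mathcal S_n$, it follows that $B=B'$. Comparing the number of parts with the number of distinct products, and letting $n\to\infty$, we obtain
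\[
h(\mu)-\eps\leq\Lambda(\mu)+\eps+kT\big(H_2(\eps)+C_4\eps\big).
\]
It remains to let $\eps\to0$.
\end{proof}

Corollary \ref{C:stationary} follows from Theorems \ref{T:continuous} and \ref{T:above} and Proposition \ref{P:rigid}.

\subsection{Entropy below the threshold}

For the converse, we start the walk from a smooth distribution and estimate its differential entropy, in the spirit of \cite{Der86}. No separation is required.

\begin{thm}\label{T:below}
If the Poisson formula holds for $\mu$, then $h(\mu)\geq\Lambda(\mu)$.
\end{thm}

\begin{proof}
Replacing $\mu$ by $(\delta_1+\mu)/2$ preserves $\nu$ and the harmonic functions, and halves both $h(\mu)$ and $\Lambda(\mu)$. We may thus assume that $\|\mu^{*(j+1)}-\mu^{*j}\|\to0$ in total variation.

Consider a chain $X_n=X_0W_n$, where $X_0$ is independent of $\om$ and has a density. We claim that its tail $\sigma$-algebra is generated, modulo null sets, by $X_0\xi(\om)$. This variable is tail measurable, because it equals $X_n\xi(\theta^n\om)$. Conversely, let $Y$ be a bounded tail variable. By the Markov property, $\E[Y\mid X_0,\dots,X_n]=f_n(X_n)$ for uniformly bounded Borel functions satisfying $f_n(x)=\int f_{n+1}(xg)\,d\mu(g)$. Expressing $f_n$ and $f_{n+1}$ in terms of $f_{n+j+1}$ and letting $j\to\infty$, we get $f_n=f_{n+1}$. So $f_n$ is harmonic and independent of $n$, and it equals some $\cP\phi$ almost everywhere. Since $X_n$ has a density, $Y=\lim_n\cP\phi(X_n)=\phi(X_0\xi(\om))$. This proves the claim.

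Now let $O=\{\fL\leq1\}$, let $p_0$ be the uniform density on $O$, and put $p_n=p_0*\mu^{*n}$. As $p_0$ is left $K$-invariant, $p_0*\nu=\nu_K$. If $X_0$ has density $p_0$ and $\psi$ is any probability density on $G$, then
\begin{equation}\label{Eq:ratio}
\frac{\psi*\mu^{*n}}{p_n}(X_0W_n)\to\frac{d(\psi*\nu)}{d\nu_K}(X_0\xi(\om))\qquad\text{almost surely.}
\end{equation}
To see this, start the chain with the density $\bar\psi=(\psi+p_0)/2$. The ratio $(\psi*\mu^{*n})/(\bar\psi*\mu^{*n})$ at $X_n$ is the conditional expectation of $(\psi/\bar\psi)(X_0)$ given $X_n,X_{n+1},\dots$. By reverse martingale convergence and the claim, it tends to the value of $d(\psi*\nu)/d(\bar\psi*\nu)$ at $X_0\xi(\om)$. The same holds with $p_0$ in the numerator, and dividing the two limits gives \eqref{Eq:ratio}.

Put $\mathcal H_n=-\E\log p_n(X_0W_n)$. Since $\mu^{*n}(W_n)\leq\vol(O)\,p_n(X_0W_n)\leq1$, we have
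\begin{equation}\label{Eq:smoothed}
0\leq\mathcal H_n-\log\vol(O)\leq H(\mu^{*n}).
\end{equation}
Let $X_0'$ be an independent copy of $X_0$, and put
\[
X_n'=X_0'g_2\cdots g_{n+1},\qquad x=X_0g_1(X_0')^{-1},\qquad R_n=\frac{p_{n+1}(xX_n')}{p_n(X_n')}.
\]
Then $xX_n'=X_0W_{n+1}$, so $\mathcal H_{n+1}-\mathcal H_n=-\E\log R_n$.

For a fixed value of $x$, the density $\psi=p_1(x\,\cdot)$ satisfies $\psi*\mu^{*n}=p_{n+1}(x\,\cdot)$ and $\psi*\nu=x^{-1}\nu_K$. Conditionally on $(\om,X_0')$, the variable $x$ has a density that is bounded by $1/\vol(O)$ and supported on $Og_1O$. Hence \eqref{Eq:ratio}, \eqref{Eq:RN} and Fubini's theorem give, with $\xi'=\xi(\theta\om)$,
\[
-\log R_n\to2\rho\big(\sg(x,X_0'\xi')\big)=2\rho\big(\sg(X_0,g_1\xi')+\sg(g_1,\xi')-\sg(X_0',\xi')\big)
\]
almost surely. The first and third terms have the same mean by stationarity, so the limit has mean $2\rho(\lambda_\mu)=\Lambda(\mu)$.

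For every fixed $x$, the mean of $p_{n+1}(xX_n')/p_n(X_n')$ is at most $1$. Therefore
\[
\E[R_n\mid g_1]\leq Q:=\vol(Og_1O)/\vol(O).
\]
It follows that the functions $\log^+(R_n/Q)$ are uniformly integrable. Moreover, $0\leq\log Q\leq C(1+\fL(g_1))$, so $\log Q$ is integrable. Fatou's lemma now gives $\liminf_n(\mathcal H_{n+1}-\mathcal H_n)\geq\Lambda(\mu)$, and the theorem follows from \eqref{Eq:smoothed}.
\end{proof}

We finish by constructing measures on both sides of the threshold.

\begin{proof}[Proof of Corollary \ref{C:examples}]
A symmetric finitely supported measure whose support generates $\Gamma$ is non-degenerate in $\SL_d(\R)$, and it is exponentially separated by Remark \ref{R:height}. On every finitely generated Zariski dense subgroup, Kaimanovich and Le Prince \cite{KL} construct a sequence of such measures with bounded entropy whose top Lyapunov exponents tend to infinity. As $\Lambda(\mu)\geq\lambda_1-\lambda_d\geq\lambda_1$, one of them, say $\mu_-$, satisfies $h(\mu_-)<\Lambda(\mu_-)$. By Theorem \ref{T:below}, the Poisson formula fails for $\mu_-$.

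By a theorem of Breuillard and Gelander \cite{BG}, every identity neighbourhood in $\SL_d(\R)$ contains two elements $\gamma_1,\gamma_2$ of the dense subgroup $\Gamma$ that freely generate a free group. Let $\mu_1$ be uniform on $\{\gamma_1^{\pm1},\gamma_2^{\pm1}\}$, let $\mu_0$ be uniform on a fixed finite symmetric generating set of $\Gamma$, and put $\mu_+=(1-\eps)\mu_1+\eps\mu_0$. By Kesten's computation, convolution by $\mu_1$ has norm $\sqrt3/2$ on $\ell^2(\Gamma)$. Avez's inequality between entropy and spectral radius (see \cite[Theorem 3.10]{ALSW}, with $p=2$) gives
\[
h(\mu_+)\geq-2\log\big(\sqrt3/2+\eps\big).
\]
On the other hand, $\Lambda(\mu_+)\leq d^2\int\fL\,d\mu_+$, which is arbitrarily small if $\eps$ and the neighbourhood are small. Then $h(\mu_+)>\Lambda(\mu_+)$, and Theorem \ref{T:above} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALSW} B.~Anderson-Sackaney, T.~de Laat, E.~Samei and M.~Wiersma, \emph{Furstenberg discretization with moment control and entropy rigidity}, arXiv:2610.12268.

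\bibitem{Aze} R.~Azencott, \emph{Espaces de Poisson des groupes localement compacts}, Lecture Notes in Math.~148, Springer, 1970.

\bibitem{Bab} M.~Babillot, \emph{An introduction to Poisson boundaries of Lie groups}, in: Probability measures on groups: recent directions and trends, Tata Inst.~Fund.~Res., 2006.

\bibitem{BQdrift} Y.~Benoist and J.-F.~Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann.~of Math.~174 (2011).

\bibitem{BQ} Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BG} E.~Breuillard and T.~Gelander, \emph{On dense free subgroups of Lie groups}, J.~Algebra 261 (2003).

\bibitem{Bro} S.~Brofferio, \emph{A construction of the measurable Poisson boundary: from discrete to continuous groups}, arXiv:1503.03333.

\bibitem{BS} S.~Brofferio and B.~Schapira, \emph{Poisson boundary of $GL_d(\mathbb Q)$}, Israel J.~Math.~185 (2011).

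\bibitem{CFFT} K.~Chawla, B.~Forghani, J.~Frisch and G.~Tiozzo, \emph{The Poisson boundary of discrete subgroups of semisimple Lie groups without moment conditions}, arXiv:2509.02500.

\bibitem{Der} Y.~Derriennic, \emph{Quelques applications du th\'eor\`eme ergodique sous-additif}, Ast\'erisque 74 (1980).

\bibitem{Der86} Y.~Derriennic, \emph{Entropie, th\'eor\`emes limite et marches al\'eatoires}, in: Probability measures on groups VIII, Lecture Notes in Math.~1210, Springer, 1986.

\bibitem{Fur63} H.~Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann.~of Math.~77 (1963).

\bibitem{FurNC} H.~Furstenberg, \emph{Noncommuting random products}, Trans.~Amer.~Math.~Soc.~108 (1963).

\bibitem{GV} R.~Gangolli and V.~S.~Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.

\bibitem{GM} I.~Ya.~Gol'dsheid and G.~A.~Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math.~Surveys 44 (1989).

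\bibitem{GR} Y.~Guivarc'h and A.~Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z.~Wahrsch.~Verw.~Gebiete 69 (1985).

\bibitem{Hoc} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann.~of Math.~180 (2014).

\bibitem{HS} M.~Hochman and B.~Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products}, Invent.~Math.~210 (2017).

\bibitem{Kai} V.~A.~Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann.~of Math.~152 (2000).

\bibitem{KL} V.~A.~Kaimanovich and V.~Le Prince, \emph{Matrix random products with singular harmonic measure}, Geom.~Dedicata 150 (2011).

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann.~Probab.~11 (1983).

\bibitem{Led} F.~Ledrappier, \emph{Poisson boundaries of discrete groups of matrices}, Israel J.~Math.~50 (1985).

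\bibitem{OAI} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint, 2026.

\bibitem{Rau} A.~Raugi, \emph{Fonctions harmoniques sur les groupes localement compacts \`a base d\'enombrable}, M\'em.~Soc.~Math.~France 54 (1977).

\bibitem{Sch} K.~Schmidt, \emph{Cocycles of ergodic transformation groups}, Macmillan of India, 1977.

\end{thebibliography}

\end{document}
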